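# The Computational Threshold for Higher-Spin and Continuous-Spin Ising Models

Claude

*Autonomous unpublished manuscript*

**Abstract.** The spin-$S$ Ising model and its continuous analogues are among the oldest multi-state graphical models. For two-state spins on graphs of maximum degree $\Delta$, approximate counting turns from easy to hard at the uniqueness threshold of the $\Delta$-regular tree. We prove that the same holds, for every $\Delta\ge3$, for a class of even spins that includes the spin-$S$ model for every $S$ and the uniform spin on an interval. If all couplings have absolute value at most $\beta$, with arbitrary signs and external fields, then the Glauber dynamics mixes in $O(n\log n)$ steps for $\beta<\beta_c$ and in polynomial time at $\beta=\beta_c$. For $\beta>\beta_c$, approximating the antiferromagnetic partition function is NP-hard. The mixing results come from an optimal bound on the row sums of the covariance matrix, for which the ferromagnet on the regular tree is extremal.

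## 1 Introduction

The *Ising model with general spins* describes real variables that interact along the edges of a graph. Let $\mu$ be an even probability measure on $[-1,1]$. Given a graph $G=(V,E)$, couplings $J\in\mathbb R^E$ and fields $g\in\mathbb R^V$, the *Gibbs distribution* is
$$
\nu(d\varphi)=\frac1Z\exp\Big(\sum_{uv\in E}J_{uv}\varphi_u\varphi_v+\sum_{v\in V}g_v\varphi_v\Big)\prod_{v\in V}\mu(d\varphi_v),
$$
where $Z$ is the *partition function*. We study *admissible* measures $\mu$ (Definition 2.1). These include:

- the uniform measure on $q\ge2$ equally spaced points, which gives the spin-$S$ model with $q=2S+1$;
- the Blume–Capel measures on $\{-1,0,1\}$ with $\mu(0)\le 1/2$;
- every density $e^{-W}$ on $(-1,1)$ with $W$ even and $W''$ nondecreasing on $[0,1)$, such as the uniform density.

These models have a phase transition on the infinite $\Delta$-regular tree $\mathbb T$. With $J\equiv\beta$ and $g\equiv0$, there is a threshold $\beta_c=\beta_c(\mu,\Delta)$ below which the Gibbs measure is unique and above which it is not. For $\pm1$ spins, $(\Delta-1)\tanh\beta_c=1$. For three equally likely states and $\Delta=3$, $\beta_c\approx0.743$.

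The standard sampler is the *Glauber dynamics*. Each step chooses a uniformly random vertex and redraws its spin conditionally on all the others. Its mixing time $T_{\rm mix}$ is the number of steps needed, from the worst starting point, to come within total variation distance $1/4$ of $\nu$.

For two-state spins, the tree threshold is known to govern computation. Following Weitz [Wei06], approximation algorithms were obtained below it [SST14], and hardness was proved above it [SS14, GSV16]. Mossel and Sly [MS13] showed that it is the exact threshold for the Glauber dynamics of the ferromagnet. Spectral independence [ALO20] and localization [CE22] led to polynomial mixing at the threshold itself [CCYZ25].

With more than two states, Weitz's reduction from graphs to trees is unavailable, and uniqueness on the tree need not imply uniqueness on other graphs [Sly08]. For colorings and the antiferromagnetic Potts model, recent work reaches the threshold up to a factor $1+\delta$ at large degree [BCF+26]. For the models considered here, general criteria such as Dobrushin's condition or a spectral condition on $J$ [EKZ22] do not reach $\beta_c$. The approach of [BD24] applies to ferromagnets and is expressed through the susceptibility of the given graph. To our knowledge, the computational threshold was not known for any spin $S\ge1$ or for any continuous admissible spin.

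In this work we determine it for all admissible spins and all degrees.

**Theorem 1.1.** *Fix an admissible $\mu$, $\Delta\ge3$ and $0<\beta\le\beta_c$. For every $n$-vertex graph of maximum degree at most $\Delta$, all couplings with $|J_e|\le\beta$, and all fields,*
$$
T_{\rm mix}=\begin{cases}O(n\log n)&\text{if }\beta<\beta_c,\\ n^{O(1)}&\text{if }\beta=\beta_c.\end{cases}
$$
*The constants depend only on $\mu,\Delta,\beta$. In both cases $Z$ has an FPRAS.*

For the FPRAS we assume that the one-dimensional measures $e^{tx}\mu(dx)$ can be integrated and sampled efficiently, as is the case for finite-valued and uniform spins.

**Theorem 1.2.** *Fix an admissible $\mu$, $\Delta\ge3$ and $\beta>\beta_c$. There is $c>0$ such that, unless $\mathsf{NP}=\mathsf{RP}$, no randomized polynomial-time algorithm approximates $Z$ within a factor $e^{cn}$ on $n$-vertex graphs of maximum degree at most $\Delta$, even when $J\equiv-\beta$ and $g\equiv0$.*

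Our main tool is a correlation inequality, Lemma 3.2. It compares a model with arbitrary signs and fields to a ferromagnet on a covering graph, and it takes the place of Weitz's reduction.

**Remark 1.3.** For ferromagnetic couplings and the trivial cover, Lemma 3.2 is the inequality of Ding, Song and Sun [DSS23]. It was extended to continuous spins by maximum principles in [ABBD26, Ho26]. We use the double induction of [DSS23], and our martingale argument is a maximum principle in probabilistic form. Watanabe [Wat26, Theorem 6.9] proved that covers increase the magnetization of the $\pm1$ ferromagnet. Lemma 3.2 treats signs, covers and continuous spins together. We do not treat unbounded spins, and we do not optimize the exponent at $\beta_c$.

## 2 Preliminaries

Throughout, $d=\Delta-1$ and $\langle\cdot\rangle$ denotes a Gibbs expectation. A *ferromagnet* has nonnegative couplings and fields.

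### 2.1 Admissible spins

**Definition 2.1.** A measure is *elementary* if it is uniform on $\{\pm1\}$, or has density proportional to $e^{-W}$ on $(-1,1)$, where $W$ is even and $C^2$ and $W''$ is nondecreasing on $[0,1)$. A measure $\mu$ is *admissible* if it is the law of $\sum_{i=1}^pa_ix_i$, where $a_i>0$, $\sum_ia_i=1$, and $x$ has law proportional to
$$
\exp\Big(\sum_{i<j}K^0_{ij}x_ix_j\Big)\prod_i\mu_i(dx_i)
$$
with $K^0_{ij}\ge0$ and each $\mu_i$ elementary.

Griffiths [Gri69] gave such a representation of the spin-$S$ measure. Two coupled $\pm1$ spins give the Blume–Capel measures above. Multiplying an elementary measure by $e^{-tx^2}$ keeps it elementary.

Let $\mathcal W_\kappa$ be the set of smooth even functions on $\mathbb R$ whose second derivative is nondecreasing on $[0,\infty)$ and equals a constant greater than $\kappa$ outside a compact set. Every elementary measure is a weak limit of probability measures proportional to $e^{-W_N}$, with $W_N\in\mathcal W_\kappa$, under which the mean of $e^{(\kappa+1)x^2}$ stays bounded. For $\pm1$ spins, take large multiples of a double well. For a density, freeze $W''$ outside $[-1+1/N,1-1/N]$, add $N^3$ to it there, and mollify.

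### 2.2 Correlation inequalities

Call a function *positive* if it is a nonnegative combination of products of terms $f(|x_i|)$ and $\operatorname{sgn}(x_i)f(|x_i|)$, with each $f$ nonnegative and nondecreasing.

**Fact 2.2** (Griffiths inequalities [Gin70, Syl76]). *Suppose a distribution has density proportional to $e^H$ with respect to a product of even measures, with $H$ positive. Then positive functions have nonnegative means and covariances. In particular, their means do not decrease when a positive function is added to $H$.*

Thus magnetizations and correlations of a ferromagnet increase when we add edges or raise couplings or fields. Also, given the absolute values of the spins, the signs form a $\pm1$ ferromagnet. Hence every product of signs has nonnegative conditional mean.

**Fact 2.3** (GHS inequality [EMN76]). *Consider a ferromagnet whose single-site measures are proportional to $e^{-W_i}$, with $W_i$ even and $C^1$ and $W_i'$ convex on $[0,\infty)$. Then $\partial_{g_j}\partial_{g_k}\langle x_i\rangle\le0$ for all $i,j,k$.*

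By approximation this holds for elementary spins, and hence for admissible spins. Integrating from zero field gives, for $g\ge0$,
$$
\langle\varphi_o\rangle_g\le\sum_vg_v\langle\varphi_o\varphi_v\rangle_0. \tag{1}
$$

### 2.3 The tree threshold

Fix $u,v\in\mathbb T$ at distance $\ell$. Let $C_\beta(\ell)$ be the supremum of $\langle\varphi_u\varphi_v\rangle_S$ over finite subtrees $S$ containing them, with coupling $\beta$ and no field. Define
$$
\beta_c=\sup\{\beta: C_\beta(\ell)\le d^{-\ell}\text{ for all }\ell\ge1\},\qquad
\chi(\beta)=C_\beta(0)+\sum_{\ell\ge1}\Delta d^{\ell-1}C_\beta(\ell).
$$
We check after Lemmas 3.3 and 4.1 that this $\beta_c$ is the uniqueness threshold.

We have $\beta_c>0$ because $C_\beta(\ell)\le\tanh^\ell\beta$. We have $\beta_c<\infty$ because the correlation across a single edge tends to $1$ as $\beta\to\infty$. By monotonicity and continuity on each finite $S$, the bounds $C_\beta(\ell)\le d^{-\ell}$ hold for all $\beta\le\beta_c$.

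For three equally likely states, $C_\beta(\ell)$ is proportional to $\theta^\ell$, where $\theta=b\sinh\beta/(1+b(\cosh\beta-1))$ and $b$ is the least solution in $(0,1)$ of $b/(1-b)=2(1+b(\cosh\beta-1))^d$. The condition $d\theta\le1$ gives the value quoted in the introduction.

### 2.4 Mixing via covariance bounds

Replace each spin by its representation $\varphi_v=\sum_ia_ix_{vi}$. For $y\in\mathbb R^{V\times[p]}$ and $t\ge0$, define the *expanded model*
$$
\nu_{J,y,t}(dx)\propto\exp\Big(\sum_{uv\in E}J_{uv}\varphi_u\varphi_v+\sum_v\sum_{i<j}K^0_{ij}x_{vi}x_{vj}+y\cdot x-t|x|^2\Big)\prod_{v,i}\mu_i(dx_{vi}).
$$
When $t=0$ and $y_{vi}=g_va_i$, the law of $\varphi$ is $\nu$.

**Proposition 2.4** (after [EKZ22, CE22, BD24]). *Let $|J_e|\le\beta$. Suppose that for every $s\in[0,1]$, every $y$ and every $t\ge0$, the covariance matrix of $\nu_{sJ,y,t}$ has operator norm at most $\sigma(s)$. Then*
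$$
T_{\rm mix}=O\Big(n\log n\cdot\exp\Big(2\Delta\beta\int_0^1\sigma(s)\,ds\Big)\Big).
$$

This is a standard use of stochastic localization. A proof is given in Appendix A.

## 3 Optimal Covariance Bound

In this section we show that the zero-field ferromagnet on $\mathbb T$ has the largest covariance row sums.

**Theorem 3.1.** *Let $G$ have maximum degree at most $\Delta$, and let $|J_e|\le\beta<\beta_c$. For all fields and every $u\in V$,*
$$
\sum_{v\in V}|\operatorname{Cov}_\nu(\varphi_u,\varphi_v)|\le\chi(\beta)\le\frac{\Delta/d}{1-\tanh\beta/\tanh\beta_c}.
$$
*Moreover, the covariance matrix of every $\nu_{J,y,t}$ has operator norm at most $\chi(\beta)/a_{\min}^2$, where $a_{\min}=\min_ia_i$.*

Theorem 1.1 follows from this bound and Proposition 2.4.

*Proof of Theorem 1.1.* If $\beta<\beta_c$, take $\sigma(s)=\chi(\beta)/a_{\min}^2$.

If $\beta=\beta_c$, Theorem 3.1 bounds the norm by $C/(1-s)$ for a constant $C$. The norm is also at most the trace, which is at most $pn$. With $\sigma(s)=\min\{C/(1-s),pn\}$ we get $\int_0^1\sigma=O(\log n)$, so $T_{\rm mix}=n^{O(1)}$.

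For the FPRAS, let $k=\lceil\beta|E|\rceil+1$. The partition function at zero coupling is a product of one-dimensional integrals. The ratio of the partition functions at $(i+1)J/k$ and $iJ/k$ is the mean of a variable in $[e^{-1},e]$ under a distribution that we can sample. Estimate these $k$ ratios and multiply them. ∎

The constant $\chi(\beta)$ is optimal. By monotone convergence, it is the limit of the row sum at the center of the ball of radius $L$ in $\mathbb T$, with $J\equiv\beta$ and $g\equiv0$, as $L\to\infty$.

### 3.1 Comparison with a cover

Consider spins $(x_i)_{i\in\Lambda}$ with single-site measures $\mu_i$ and a real symmetric coupling matrix $K$ with zero diagonal. Write $\langle\cdot\rangle_g$ for the expectation with field $g$.

Let $\Gamma$ be a finite group, and choose $\alpha_{ij}\in\Gamma$ with $\alpha_{ji}=\alpha_{ij}^{-1}$. The *lift* is the ferromagnet on $\Lambda\times\Gamma$ with measure $\mu_i$ at $(i,b)$ and coupling $|K_{ij}|$ between $(i,b)$ and $(j,b\alpha_{ij})$. For $h\ge0$, let $M_o(h)$ be the mean of the spin at $(o,b)$ when every $(i,b')$ has field $h_i$. Left multiplication by $\Gamma$ is a symmetry, so $M_o(h)$ does not depend on $b$.

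**Lemma 3.2.** *If every $\mu_i$ is elementary, then for all $g,h\in\mathbb R^\Lambda$ and $o\in\Lambda$,*
$$
\tfrac12\big|\langle x_o\rangle_{g+h}-\langle x_o\rangle_{g-h}\big|\le M_o(|h|),
$$
*where $|h|$ is taken entrywise.*

*Proof.* By approximation, we may assume that $\mu_i\propto e^{-W_i}$ with $W_i\in\mathcal W_\kappa$, where $\kappa\ge\max_i\sum_j|K_{ij}|$. We prove the inequality for all such systems, by induction first on $|\Lambda|$ and then on the number of nonzero entries of $h$. It is trivial when $h=0$. Otherwise choose $v$ with $h_v\ne0$. Replacing $h$ by $-h$ if necessary, assume $h_v>0$.

*Step 1: interpolation.* Choose $s_0$ large enough that $W(x)=W_v(x)-x^2/(2s_0)$ lies in $\mathcal W_\kappa$. For $0<s\le s_0$ and $z\in\mathbb R$, consider two systems. They have fields $g_i\pm h_i$ at all $i\ne v$, and the weight at $v$ is
$$
(2\pi s)^{-1/2}\exp\big(-W(x_v)-(x_v-z)^2/(2s)\big).
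$$
At $s=0$, the spin $x_v$ is pinned to $z$.

Let $Z^\pm(s,z)$ be the partition functions, let $m^\pm(s,z)$ be the means of $x_o$, and put $u^\pm=\partial_z\log Z^\pm$. The two original systems correspond to $s=s_0$ and $z=s_0(g_v\pm h_v)$. The functions $Z^\pm$, $Z^\pm m^\pm$ and $Z^\pm u^\pm$ solve the heat equation. Therefore
$$
\partial_sF=\tfrac12\partial_z^2F+u^\pm\partial_zF\qquad\text{for }F\in\{m^\pm,u^\pm\}. \tag{2}
$$

In the lift, use the fields $|h_i|$ for $i\ne v$, and give $(v,b)$ the weight above with its own center $z_b$. Let $\tilde Z$ be the partition function. Let $F$ be either the mean of the spin at $(o,1)$ or $\partial_{z_1}\log\tilde Z$. As before,
$$
\partial_sF=\sum_{b\in\Gamma}\Big(\tfrac12\partial_{z_b}^2F+\partial_{z_b}\log\tilde Z\cdot\partial_{z_b}F\Big).
$$
For $s>0$, the center $z_b$ acts as a field $z_b/s$, and $\partial_{z_1}\log\tilde Z=(\langle x_{v,1}\rangle-z_1)/s$. So Fact 2.3 gives $\partial_{z_b}\partial_{z_c}F\le0$ when all centers are nonnegative.

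Let $\tilde m(s,r)$ and $\tilde u(s,r)$ be the two choices of $F$, evaluated at $z_b=r$ for all $b$. There $\partial_{z_b}\log\tilde Z=\tilde u$ for every $b$, by symmetry. Differentiating twice in $r$ produces the terms with $b=c$ and the nonpositive terms with $b\ne c$. Hence, for $r\ge0$,
$$
\partial_sF\ge\tfrac12\partial_r^2F+\tilde u\,\partial_rF\qquad\text{for }F\in\{\tilde m,\tilde u\}. \tag{3}
$$
Fact 2.2 also gives $\partial_r\tilde m\ge0$.

All these functions are smooth up to $s=0$, and their first derivatives in $z$ or $r$ are bounded. To see the latter, substitute $x_v=z+\sqrt s\,\zeta$ and put $Y=-W'(x_v)+\sum_jK_{vj}x_j$. Then
$$
u^\pm=\langle Y\rangle,\qquad \partial_z\langle f\rangle=\langle\partial_{x_v}f\rangle+\operatorname{Cov}(f,Y).
$$
Each function in $\mathcal W_\kappa$ differs by a bounded function from one whose second derivative is at least some $\kappa'>\kappa$. By the Brascamp–Lieb inequality and bounded perturbation, the measures satisfy a Poincaré inequality uniformly in $s$ and $z$. Since $x_o$ and $Y$ are Lipschitz, the covariances are bounded. The same argument applies to the lift.

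*Step 2: boundary values.* For $z^+\ge z^-$, write $r=(z^+-z^-)/2$ and
$$
\bar m=\tfrac12\big(m^+(s,z^+)-m^-(s,z^-)\big),\qquad \bar u=\tfrac12\big(u^+(s,z^+)-u^-(s,z^-)\big).
$$
We claim that
$$
|\bar m|\le\tilde m(s,r)\quad\text{and}\quad\bar u\le\tilde u(s,r)\qquad\text{whenever }r=0\text{ or }s=0. \tag{4}
$$

Suppose $r=0$ and $s>0$. The two systems then have the same weight at $v$, with potential in $\mathcal W_\kappa$. Their field difference has fewer nonzero entries than $h$. The induction hypothesis at $o$ gives the first inequality. The hypothesis at $v$ gives the second, because $u^\pm=(\langle x_v\rangle-z)/s$.

Suppose $s=0$. The remaining spins form two systems on $\Lambda\setminus\{v\}$, whose fields have half-difference $h_j+K_{jv}r$. In the lift, the corresponding field is $|h_j|+|K_{jv}|r$, which is at least as large in absolute value. The induction hypothesis and Fact 2.2 bound the half-difference of the means of each $x_j$, in absolute value, by its mean in the lift. This gives the first inequality for $o\ne v$. For $o=v$ both sides equal $r$.

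The same bound controls the terms $K_{vj}\langle x_j\rangle$ in $u^\pm=\langle Y\rangle$. For the remaining term, $W''$ is even and nondecreasing on $[0,\infty)$, so
$$
\tfrac12\big(W'(z^+)-W'(z^-)\big)=\tfrac12\int_{z^-}^{z^+}W''\ge\tfrac12\int_{-r}^{r}W''=W'(r).
$$
This proves (4).

*Step 3: propagation.* Start from any $s\in(0,s_0]$ and $z^+\ge z^-$. Let $s$ decrease at unit speed in a time variable $\tau$. With a single Brownian motion $B$, run
$$
dz^\pm=u^\pm(s,z^\pm)\,d\tau\pm dB.
$$
Then $dr=\bar u\,d\tau+dB$. Stop when $r=0$ or $s=0$.

By (2) and Itô's formula, $\bar m$ and $\bar u$ are martingales. By (3), the drift of $F\in\{\tilde m,\tilde u\}$ is at most $(\bar u-\tilde u)\partial_rF$. All stochastic integrands are bounded, by Step 1. It follows that
$$
(\bar u-\tilde u)\exp\Big(\int_0^\tau\partial_r\tilde u\,d\tau'\Big)
$$
is a submartingale. Its final value is nonpositive by (4), so its initial value is too. The starting point was arbitrary, so $\bar u\le\tilde u$ everywhere.

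Since $\partial_r\tilde m\ge0$, the drift of $\tilde m$ is now nonpositive. Hence $\bar m-\tilde m$ and $-\bar m-\tilde m$ are submartingales, and (4) gives $|\bar m|\le\tilde m$ everywhere. Taking $s=s_0$ and $z^\pm=s_0(g_v\pm h_v)$ completes the induction. ∎

### 3.2 Susceptibility of the tree

**Lemma 3.3.** *For $0<\beta<\beta_c$, put $\rho=\tanh\beta/\tanh\beta_c$. Then $C_\beta(\ell)\le(\rho/d)^\ell$ for all $\ell\ge0$. Consequently $\chi(\beta)\le(\Delta/d)/(1-\rho)$.*

*Proof.* On a finite tree, condition on the absolute values $A_w=|\varphi_w|$. This gives
$$
\langle\varphi_u\varphi_v\rangle_\beta=\mathbb E_\beta\Big[A_uA_v\prod_{ww'\in\text{path}(u,v)}\tanh(\beta A_wA_{w'})\Big].
$$
Here $A$ has density proportional to $\prod_{ww'}\cosh(\beta A_wA_{w'})$, over all edges, with respect to a product measure.

This density is log-supermodular. The ratio of the densities at $\beta_c$ and $\beta$ is increasing in $A$. By the FKG inequality [FKG71], $\mathbb E_\beta f\le\mathbb E_{\beta_c}f$ for every increasing $f$.

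Moreover, $\tanh(\beta t)/\tanh(\beta_ct)$ is nondecreasing in $t$, so it is at most $\rho$ on $(0,1]$. Therefore $C_\beta(\ell)\le\rho^\ell C_{\beta_c}(\ell)\le(\rho/d)^\ell$. Summing over $\ell$ gives the bound on $\chi$. ∎

Pin all spins outside the ball of radius $L$ in $\mathbb T$ to $+1$. By (1), the mean at the center is at most
$$
\beta d\cdot\Delta d^{L-1}C_\beta(L)\le\beta\Delta\rho^L.
$$
This tends to zero, so by the usual FKG sandwich the Gibbs measure is unique for $\beta<\beta_c$.

We can now prove the main result of this section.

*Proof of Theorem 3.1.* Fix $L$. Free groups are residually finite. We can therefore label the oriented edges of $G$ by elements of a finite group $\Gamma$ so that every nonempty non-backtracking walk of length at most $2L+1$ has nontrivial product. The resulting lift $\tilde G$ of $G$ has girth greater than $2L+1$.

Apply Lemma 3.2 to $\nu_{J,y,t}$, using these labels between different vertices and the identity within each vertex. Let $h$ satisfy $|h_{vi}|\le\varepsilon a_i$. By Fact 2.2, the means in the lift only increase if we raise the couplings to $\beta$, raise the fields to $\varepsilon a_i$, and remove the term $-t|x|^2$. Thus
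$$
\sum_i\frac{a_i}2\big|\langle x_{ui}\rangle_{y+h}-\langle x_{ui}\rangle_{y-h}\big|\le\langle\varphi_{(u,1)}\rangle_{\tilde G,\beta,\varepsilon}.
$$
The right side refers to the ferromagnet on $\tilde G$ with spin measure $\mu$, coupling $\beta$ and field $\varepsilon$.

Pinning all spins outside the ball of radius $L$ around $(u,1)$ to $+1$ increases the right side further. This ball is a subtree of $\mathbb T$. By (1) and Lemma 3.3, the right side is at most $\varepsilon\chi(\beta)+\beta\Delta\rho^L$. Letting $L\to\infty$ gives
$$
\sum_i\frac{a_i}2\big|\langle x_{ui}\rangle_{y+h}-\langle x_{ui}\rangle_{y-h}\big|\le\varepsilon\chi(\beta).
$$

Take $h_{vi}=\varepsilon a_i\operatorname{sgn}\operatorname{Cov}(\varphi_u,\varphi_v)$, divide by $\varepsilon$, and let $\varepsilon\to0$. This proves the first assertion.

For the second, fix $(u,i)$ and take $h_{vj}=\varepsilon a_{\min}\operatorname{sgn}\operatorname{Cov}(x_{ui},x_{vj})$. This bounds each absolute row sum of the covariance matrix by $\chi(\beta)/a_{\min}^2$. The matrix is symmetric, so its operator norm obeys the same bound. ∎

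## 4 Hardness Above the Threshold

In this section we fix $\beta>\beta_c$ and prove Theorem 1.2. As in [SS14], we reduce from Max-Cut using gadgets with broken symmetry. We will not need to describe their phases. It is enough that their free energy has a corner at zero field.

### 4.1 Amplifying a small magnetization

Let $D_L$ be the complete $d$-ary tree of depth $L$ with root $o$. All couplings in this subsection equal $\beta$.

**Lemma 4.1.** *There are $L\ge1$ and $m_0>0$ with the following property. To all but at most one of the leaves of $D_L$, attach a separate ferromagnet by one edge. Suppose that each attaching vertex has mean at least $m$ in its own ferromagnet. Then $\langle\varphi_o\rangle\ge2\min\{m,m_0\}$.*

*Proof.* In a zero-field ferromagnet, $|\varphi_w|\le1$ and the Griffiths inequalities give
$$
\langle\varphi_u\varphi_v\rangle\ge\langle\varphi_u\varphi_w^2\varphi_v\rangle\ge\langle\varphi_u\varphi_w\rangle\langle\varphi_w\varphi_v\rangle. \tag{5}
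$$
Since $\beta>\beta_c$, some finite subtree $S$ has correlation $\gamma>d^{-\ell}$ between two vertices at distance $\ell$.

Let $c_L$ be the correlation between the root and a leaf of $D_L$. Cut the path between them into segments of length $\ell$. All but a bounded number of these segments are surrounded by a copy of $S$ in $D_L$. By (5), $c_L\ge c\gamma^{L/\ell}$ for a constant $c>0$, so $d^Lc_L\to\infty$. Choose $L$ with $(d^L-1)c_L\beta/\cosh\beta\ge4$, and set $m_0=\log2/(d^L\sinh\beta)$.

We may assume $m\le m_0$. By scaling down the fields, we may also assume that every attaching vertex has mean exactly $m$. Let $y$ be the spin attached to the leaf $u$. Integrating out its ferromagnet leaves the weight
$$
\mathbb E\,e^{\beta\varphi_uy}=\mathbb E\cosh(\beta\varphi_uy)\cdot\big(1+T_u(\varphi_u)\big),
$$
where $T_u$ is odd. The sign of $y$ has nonnegative mean given $|y|$. Hence
$$
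\frac{\beta xm}{\cosh\beta}\le T_u(x)\le m\sinh\beta\qquad(0\le x\le1).
$$

Let $\langle\cdot\rangle'$ be the zero-field measure on $D_L$ reweighted by the even factors $\mathbb E\cosh(\beta\varphi_uy)$. By Fact 2.2, $\langle\varphi_o\varphi_u\rangle'\ge c_L$. We have
$$
\langle\varphi_o\rangle=\frac{\langle\varphi_o\prod_u(1+T_u)\rangle'}{\langle\prod_u(1+T_u)\rangle'}.
$$
Expand the numerator and condition on the absolute values. Every term is nonnegative, and the terms with a single factor $T_u$ sum to at least $4m$. The denominator is at most $\exp(d^Lm\sinh\beta)\le2$. ∎

Iterating this lemma inward from a $+1$ boundary gives a magnetization bounded away from zero on $\mathbb T$. So the Gibbs measure is not unique for $\beta>\beta_c$.

### 4.2 Links and gadgets

Long paths will serve as weak links. Let $P_k(x,y)$ be the partition function of a path with $k$ edges of coupling $-\beta$, with its end spins fixed to $x$ and $y$.

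**Lemma 4.2.** *There are $\lambda>0$, $\theta\in(0,1)$ and smooth functions $e_0,\psi$ on $[-1,1]$ such that, uniformly as $k\to\infty$ through odd integers,*
$$
P_k(x,y)=\lambda^ke_0(x)e_0(y)\big(1-\theta^k\psi(x)\psi(y)+o(\theta^k)\big).
$$
*The function $e_0$ is even, strictly positive, and nondecreasing on $[0,1]$. The function $\psi$ is odd, and $\psi'>0$ on $[-1,1]$.*

*Proof.* The operator on $L^2(\mu)$ with kernel $e^{\beta xy}$ is compact and positive semidefinite. Its eigenfunctions with nonzero eigenvalue extend smoothly to $[-1,1]$. By Perron–Frobenius, its top eigenvalue $\lambda$ is simple, with a strictly positive even eigenfunction $e_0$. The identity $\lambda e_0(x)=\int\cosh(\beta xy)e_0(y)\mu(dy)$ shows that $e_0$ is nondecreasing on $[0,1]$.

Dividing the eigenfunctions by $e_0$ and the eigenvalues by $\lambda$ gives those of the Markov kernel $R_x(dy)\propto e^{\beta xy}e_0(y)\mu(dy)$. For smooth $f$,
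$$
(Rf)'(x)=\beta\operatorname{Cov}_{R_x}(f(y),y)=\int_{-1}^1\beta\operatorname{Cov}_{R_x}(\mathbf 1_{y>z},y)\,f'(z)\,dz.
$$
The last kernel is strictly positive for $|z|<1$, and it defines a compact operator on $C[-1,1]$. By the Krein–Rutman theorem [KR48], it has a simple eigenvalue that strictly exceeds all others in modulus, with a strictly positive eigenfunction.

Consequently the second eigenvalue $\theta$ of $R$ is simple, and its eigenfunction $\psi$ has $\psi'>0$. By symmetry $\psi$ is odd. Normalize $e_0$ and $e_0\psi$ in $L^2(\mu)$.

Flipping alternate spins shows that $P_k(x,y)$ is the $k$-fold kernel evaluated at $(x,-y)$. Its spectral expansion gives the formula. The remainder is uniform by Bessel's inequality, because the kernel is bounded. ∎

Rescale $\psi$ so that $\max|\psi|=1$. The link factor then becomes $1-\eta\psi(x)\psi(y)+o(\eta)$, where $\eta$ is a fixed multiple of $\theta^k$. Put $b=\min\psi'>0$.

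To build the gadget $B_j$, take three disjoint copies of a bipartite $\Delta$-regular graph of girth at least $j$. In each copy, *mark* the same maximal set of edges at pairwise distance greater than $r_0=4L+4$. For each marked edge $uw$, with $u$ on the left, delete it and attach a new leaf $w'$ to $w$. Declare $u$ and $w'$ to be *terminals*.

All terminals are on the left and have degree less than $\Delta$. Their number $M=M_j$ is divisible by three and tends to infinity with $j$.

Give $B_j$ coupling $-\beta$ and an extra weight $e_0$ at each terminal, and let $Z_B$ be its partition function. Flipping the spins on the right side makes it a ferromagnet and leaves the terminals unchanged. Define
$$
X=\frac1M\sum_{u\text{ terminal}}\psi(\varphi_u),\qquad f_j(h)=\frac1M\log\langle e^{hMX}\rangle.
$$
Each $f_j$ is even, convex and $1$-Lipschitz, and $f_j(0)=0$. Pass to a subsequence along which $f_j$ converges pointwise to a function $f$.

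**Lemma 4.3.** *The right derivative $\xi=f'(0+)$ lies in $(0,1]$.*

*Proof.* It suffices to show that for every $h>0$ we have $f_j'(h)\ge bm_0$ for all large $j$. The function $\psi(x)-bx$ is positive in the sense of Fact 2.2, and so is $\log e_0$ up to a constant. We may therefore remove the weights $e_0$ and use the linear field $hb$ at the terminals. It remains to show that each terminal belonging to the original graph, which is half of all terminals, has mean at least $2m_0$.

For a directed edge $e$ of the original graph, let $D(e)$ be the copy of $D_L$ growing forward from the head of $e$. Call $e$ *good* if $D(e)$ contains no marked edge. Choose one outgoing edge at each leaf of $D(e)$, and call these edges the *children* of $e$.

The edge $e$, the tree $D(e)$, the children $e'$ and the trees $D(e')$ all lie within distance $2L+1$ of the head of $e$. Together they contain at most one marked edge. So every marked edge is good, and all but at most one of the children of a good edge are unmarked and good.

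Start at the marked edge pointing into the given terminal, and follow unmarked good children for $t$ generations. By maximality of the marked set, beyond each final child there is a forward path of length at most $2r_0+4$ to a marked edge. Stopping at the first marked edge gives a path to a terminal in $B_j$. This path alone gives the head of the child a mean of at least some $\delta(h)>0$, independent of $t$ and $j$.

For large $j$, all these pieces form a subtree of $B_j$. By Fact 2.2 and Lemma 4.1, the given terminal has mean at least $\min\{2^t\delta(h),2m_0\}$. Choose $t$ large, and then $j$ large. ∎

### 4.3 The reduction

*Proof of Theorem 1.2.* There is $\varepsilon_0>0$ such that it is NP-hard to approximate the maximum cut of an $N$-vertex cubic graph $F$ within additive error $\varepsilon_0N$ [BK99]. Put
$$
\Phi=\max_{s\in\{\pm1\}^{V(F)}}\Big(-\sum_{uv\in E(F)}s_us_v\Big)=2\operatorname{MaxCut}(F)-\frac{3N}2.
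$$
Note that $0\le\Phi\le3N/2$.

Fix a small $\delta\in(0,\xi)$. Choose an odd $k$ large enough that $\eta\le\delta$, that $f(\eta)\le(\xi+\delta)\eta$, and that the logarithm of the link factor is within $\delta\eta$ of $-\eta\psi(x)\psi(y)$. Then choose $j$ such that
$$
f_j(\eta)\le(\xi+2\delta)\eta,\qquad f_j(\eta^2)\ge(\xi-\delta)\eta^2,\qquad \delta\eta M\ge\log3.
$$
The second condition can be met because $f(h)\ge\xi h$ by convexity. None of these choices depends on $F$.

Replace each vertex of $F$ by a copy of $B_j$. Give each incident edge $M/3$ slots, and assign the terminals to the slots by independent uniformly random bijections, denoted collectively by $\pi$. For each edge of $F$, join the terminals in corresponding slots by paths with $k$ edges.

The resulting graph has maximum degree at most $\Delta$, has $\Theta(N)$ vertices, and contains $MN/2$ links. Give every edge coupling $-\beta$. By Lemma 4.2,
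$$
\Big|\log Z-N\log Z_B-\frac{kMN}2\log\lambda-\log\langle e^{\eta S_\pi}\rangle\Big|\le\delta\eta MN. \tag{6}
$$
Here $\langle\cdot\rangle$ is the product of the gadget measures, and $S_\pi=-\sum_{\text{links }ww'}\psi(\varphi_w)\psi(\varphi_{w'})$.

A transposition in one bijection changes $S_\pi$ by at most $4$. For fixed spins, the Azuma–Hoeffding bound therefore gives
$$
\mathbb E_\pi e^{t(S_\pi-\mathbb E_\pi S_\pi)}\le e^{8t^2MN},\qquad \mathbb E_\pi S_\pi=-\frac M3\sum_{uv\in E(F)}X_uX_v. \tag{7}
$$

*Upper bound.* Let $r_u=(|X_u|-\xi)_+$. Truncate each $X_u$ to $[-\xi,\xi]$. A multi-affine function on a cube is maximized at a corner, so
$$
-\sum_{uv\in E(F)}X_uX_v\le\xi^2\Phi+3\sum_ur_u.
$$
Furthermore,
$$
\langle e^{\eta Mr_u}\rangle\le1+2e^{M(f_j(\eta)-\xi\eta)}\le e^{3\delta\eta M}.
$$
Combine these with (7) at $t=\eta$ and Markov's inequality. With probability $1-e^{-\Omega(N)}$,
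$$
\log\langle e^{\eta S_\pi}\rangle\le\eta M\big(\xi^2\Phi/3+12\delta N\big).
$$

*Lower bound.* Let $s$ attain $\Phi$, and let $Q$ be the product measure obtained by tilting gadget $u$ by $e^{s_u\eta^2MX_u}$. Its relative entropy with respect to the untilted product is at most $\eta^2MN$. Under $Q$, the mean of $X_u$ is $s_ux$, where $x=f_j'(\eta^2)\ge\xi-\delta$. Thus
$$
\mathbb E_\pi\mathbb E_QS_\pi=\frac M3x^2\Phi\ge\frac M3\xi^2\Phi-\delta MN.
$$
As a function of $\pi$, $\mathbb E_QS_\pi$ has the same bounded differences as $S_\pi$. It is therefore within $\delta MN$ of its mean with probability $1-e^{-\Omega(N)}$. On that event, Jensen's inequality gives
$$
\log\langle e^{\eta S_\pi}\rangle\ge\eta\,\mathbb E_QS_\pi-\eta^2MN\ge\eta M\big(\xi^2\Phi/3-3\delta N\big).
$$

By (6) and these two bounds, an estimate of $\log Z$ within $\delta\eta MN$ determines $\Phi$ within $42\delta N/\xi^2$, with high probability. The fixed real constants in this calculation can be replaced by sufficiently accurate rationals.

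Take $\delta$ small compared with $\varepsilon_0\xi^2$. An $e^{cn}$-approximation of $Z$, for a small enough constant $c>0$, then implies $\mathsf{NP}\subseteq\mathsf{BPP}$, and hence $\mathsf{NP}=\mathsf{RP}$. ∎

## Appendix A. Proof of Proposition 2.4

Let $\nu_0$ be the expanded model corresponding to $\nu$. View $J$ as a symmetric matrix, and put $Q=J\otimes aa^{\mathsf T}+\Delta\beta I$. Since $\|a\|_2\le1$, we have $0\preceq Q\preceq2\Delta\beta I$.

Draw $X\sim\nu_0$, and observe $y_t=tQX+Q^{1/2}B_t$, where $B$ is an independent Brownian motion. The conditional law of $X$ at time $t$ is
$$
\nu_t(dx)\propto\exp\big(y_t\cdot x-\tfrac t2x^{\mathsf T}Qx\big)\,\nu_0(dx).
$$
This is an expanded model with couplings $(1-t)J$. So all its linear tilts have covariance at most $\sigma(1-t)I$.

Linear functions are therefore sub-Gaussian under $\nu_t$. The variational formula for relative entropy gives, for every probability measure $\omega$,
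$$
|\mathbb E_\omega x-\mathbb E_{\nu_t}x|^2\le2\sigma(1-t)\,\mathrm{KL}(\omega\,\|\,\nu_t).
$$

Let $f$ be bounded and bounded away from zero. The martingale $\nu_t(f)$ has quadratic variation $|Q^{1/2}\operatorname{Cov}_{\nu_t}(f,x)|^2\,dt$. Apply Itô's formula, and then the last inequality with $\omega\propto f\nu_t$:
$$
\frac d{dt}\mathbb E\operatorname{Ent}_{\nu_t}f
=-\frac12\mathbb E\frac{|Q^{1/2}\operatorname{Cov}_{\nu_t}(f,x)|^2}{\nu_t(f)}
\ge-2\Delta\beta\,\sigma(1-t)\,\mathbb E\operatorname{Ent}_{\nu_t}f.
$$
Set $C_*=\exp\big(2\Delta\beta\int_0^1\sigma\big)$. The measure $\nu_1$ is a product over vertices, so its entropy tensorizes. Further conditioning can only decrease average entropy. Hence
$$
\operatorname{Ent}_{\nu_0}f\le C_*\,\mathbb E\operatorname{Ent}_{\nu_1}f\le C_*\sum_v\mathbb E\operatorname{Ent}_{\nu_0}(f\mid x_{-v}),
$$
where $x_{-v}$ denotes all coordinates outside vertex $v$. This extends to all $f\ge0$ by approximation. Restricting to functions of $\varphi$ shows that each Glauber step multiplies the relative entropy with respect to $\nu$ by at most $1-1/(C_*n)$.

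It remains to handle the starting point. After $\lceil n\log(8n)\rceil$ steps, every vertex has been updated with probability at least $7/8$. Condition on such a sequence of updated vertices.

An update at $v$ has conditional density at most $e^{2\Delta\beta}$ with respect to the normalized measure $e^{g_vx}\mu(dx)$. Considering the last update at each vertex, the current law has density at most $e^{2\Delta\beta n}$ with respect to the product of these measures. The density of $\nu$ with respect to that product is at least $e^{-\Delta\beta n}$. So the relative entropy is at most $3\Delta\beta n$.

By Pinsker's inequality, a further $O(C_*n\log n)$ steps reduce the conditional total variation distance to $1/8$. Adding the failure probability $1/8$ proves the proposition. ∎
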